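\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{a4wide,amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Gc}{\Gamma_{\rm c}}
\newcommand{\Gv}{\Gamma_{\rm v}}
\newcommand{\Ec}{E_{\rm c}}
\newcommand{\Ev}{E_{\rm v}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
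\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[On injectivity of the partial data forward map of EIT]{On injectivity of the partial data forward map of planar electrical impedance tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the measurement configurations for which the forward map of planar electrical impedance tomography is injective. Currents are driven through one open subset of the boundary of a simply connected Lipschitz domain, and voltages are recorded on another, which may be disjoint from the first. We prove that these data determine a bounded measurable conductivity if and only if the two sets are interlaced, that is, two points of one set separate two points of the other. If the sets are not interlaced, every conductivity belongs to a one-parameter family with identical data. Nothing is assumed about the conductivity near the boundary. In the interlaced case, anisotropic conductivities are determined up to a change of variables, and countably many four-electrode measurements suffice. The proof uses a lattice of solutions with prescribed zeros and poles on the boundary and a discrete argument principle on that lattice.
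\end{abstract}

\maketitle

{\narrower\noindent Keywords: Calder\'on problem, Neumann-to-Dirichlet map, partial data, disjoint data, Beltrami equation, electrical impedance tomography.

\medskip\noindent 2020 Mathematics Subject Classification: 35R30, 35J15, 30C62.\par}

\section{Introduction}

{\em Electrical impedance tomography} (EIT) seeks the conductivity $\sigma$ of a body $\Omega$ from currents and voltages at its surface. In the continuum model, the electric potential obeys
\begin{equation}\label{eq:intro}
\nabla\cdot(\sigma\nabla u)=0\qquad\text{in }\Omega,
\end{equation}
and the measurement is the {\em Neumann-to-Dirichlet} (ND) map $\Lambda(\sigma)$, which sends a boundary current to the boundary voltage it produces. In this work $\Omega$ is planar and simply connected, and $\sigma$ is only required to be bounded away from zero and infinity.

Reconstruction algorithms usually fit a conductivity to the data by linearization. Hyv\"onen and Mustonen \cite{HM} found numerically that this fitting problem becomes much closer to linear when both $\sigma$ and $\Lambda(\sigma)$ are replaced by their logarithms. Garde, Hyv\"onen and Kuutela \cite{GHK} then proved that the resulting forward map is continuously Fr\'echet differentiable on $L^\infty(\Omega)$. Their analysis concerns the complete ND map. In practice, only a part of the boundary may be accessible, and voltages are often read from electrodes that carry no current, in order to suppress the effect of contact impedances (cf.~\cite{SCI}). The data then form a block of $\Lambda(\sigma)$, with currents on a set $\Gc$ and voltages on a set $\Gv$ that need not meet $\Gc$. Before choosing a parametrization for such a forward map, one needs to know whether it is injective. We answer this question for every pair of open sets.

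With complete data, Calder\'on's uniqueness problem \cite{Calderon} was solved in the plane by Nachman \cite{Nachman} for conductivities with two derivatives, and by Astala and P\"aiv\"arinta \cite{AP} for bounded measurable ones. Astala, Lassas and P\"aiv\"arinta \cite{ALP} treated anisotropic conductivities. They also obtained a partial data theorem, which requires both the local ND map and the local Dirichlet-to-Neumann map on the same set. For sufficiently smooth conductivities, one local map is enough, by the work of Imanuvilov, Uhlmann and Yamamoto \cite{IUY10,IUY15} and of Guillarmou and Tzou \cite{GT}. If the conductivity is a known constant near the boundary, analyticity allows even point measurements \cite{HPS}. In higher dimensions, recent preprints give uniqueness for smooth conductivities when input and observation share a boundary patch \cite{OAI1}, and nonuniqueness for bounded measurable conductivities in dimension three \cite{OAI2}.

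Less is known about disjoint sets, which appear among the open problems in the survey \cite{KS}. The closest positive result is due to Imanuvilov, Uhlmann and Yamamoto \cite{IUY11}. It concerns smooth coefficients and Dirichlet inputs on two arcs that alternate with two observation arcs. In the negative direction, Daud\'e, Kamran and Nicoleau found counterexamples and a conformal gauge invariance for disjoint data on Riemannian manifolds; see \cite{DKN} and the references therein.

We show that alternation is exactly the right condition for the ND map, and that it suffices without any regularity. The data determine the conductivity if and only if $\Gc$ and $\Gv$ are {\em interlaced}. Four arbitrarily short alternating arcs therefore determine every bounded measurable conductivity, whereas two complementary arcs determine none. To our knowledge, no uniqueness theorem for disjoint data was known for conductivities that may be discontinuous up to the boundary.

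The main difficulty is that disjoint data never provide both the current and the voltage where the current enters. In particular, the exponentially growing solutions of \cite{AP} cannot be read from the data. We replace them by solutions that resemble real rational functions, with poles on $\Gc$ and zeros on $\Gv$. Their multiplicities near four alternating points are arranged in a planar lattice, which takes over the role of the complex frequency. Comparing two conductivities on this lattice yields a piecewise affine map of the plane that never reverses orientation, and interlacing makes the degree of its logarithm equal to one. The idea of combining subexponential asymptotics with degree arguments in both the frequency and the space variable is taken from \cite{AP}. For a constant conductivity our lattice solutions are akin to the discrete exponentials of \cite{Kenyon}, and the piecewise affine map resembles the T-graphs of Kenyon and Sheffield \cite{KenyonSheffield}. No theorem from these three papers is used. The counterexamples come from a Liouville transformation of the stream function, in the spirit of the gauge in \cite{DKN}.

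After the notation has been fixed below, Section~\ref{sec:setting} describes the measurements and states the results. Section~\ref{sec:rational} constructs the rational solutions and finds their asymptotics. The lattice and the argument principle are the subject of Section~\ref{sec:lattice}, and the proofs are completed in Section~\ref{sec:proofs}. An appendix contains the facts we need about the Beltrami equation.

\subsection{Notation and terminology}

We identify $\R^2$ with $\C$, also for gradients, so that multiplication by $\ii$ is a rotation by a right angle. The upper half-plane is $\Hp$. For $\xi\in\overline{\Hp}\setminus\{0\}$, the argument and the imaginary part of $\log\xi$ are taken in $[0,\pi]$. Currents and potentials are real-valued, and all vector spaces are over $\R$.

Throughout, $\Omega\subset\C$ is a bounded simply connected Lipschitz domain with positively oriented boundary. For an open $\Gamma\subset\partial\Omega$, the space $L^2_\diamond(\Gamma)$ consists of the functions in $L^2(\partial\Omega)$ that have zero mean and vanish outside $\Gamma$. The inner product of $L^2(\partial\Omega)$ is $\langle\cdot,\cdot\rangle$.

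A {\em conductivity} is a measurable field $\sigma$ of symmetric $2\times2$ matrices with $C^{-1}I\le\sigma\le CI$ for some $C\geq 1$. The isotropic conductivities, that is, the scalar ones, form the set $L^\infty_+(\Omega)$. The push-forward of $\sigma$ by a quasiconformal map $F$ is
\[
F_*\sigma:=\frac{DF\,\sigma\,DF^{\rm T}}{\det DF}\circ F^{-1}.
\]

\section{The setting and main results}\label{sec:setting}

\subsection{Neumann-to-Dirichlet operator and stream functions}\label{sec:stream}

A current $g\in L^2_\diamond(\partial\Omega)$ produces the potential $u\in H^1(\Omega)/\R$ that satisfies
\begin{equation}\label{eq:var}
\int_\Omega\sigma\nabla u\cdot\nabla\phi\dd x=\langle g,\phi|_{\partial\Omega}\rangle\qquad\text{for all }\phi\in H^1(\Omega),
\end{equation}
and $\Lambda(\sigma)g$ is the mean-free trace of $u$. As $\Omega$ is simply connected, $u$ has a {\em stream function} $v$, defined up to a constant by
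\begin{equation}\label{eq:stream}
\nabla v=\ii\,\sigma\nabla u .
\end{equation}
The trace of $v$ is a primitive of $g$ along $\partial\Omega$, and
\begin{equation}\label{eq:dual}
\nabla\cdot(\sigma^*\nabla v)=0,\qquad\sigma^*:=\sigma/\det\sigma .
\end{equation}
For an isotropic conductivity, $\sigma^*=1/\sigma$. If $v_g$ and $v_h$ are the stream functions of the currents $g$ and $h$, then
\begin{equation}\label{eq:form}
\langle h,\Lambda(\sigma)g\rangle=\int_\Omega\sigma^*\nabla v_g\cdot\nabla v_h\dd x .
\end{equation}

Conversely, every solution of \eqref{eq:dual} is the stream function of some potential. We use two kinds of boundary values $\beta$ for \eqref{eq:dual}. If $\beta$ is Lipschitz, the $H^1$ solution is continuous on $\overline\Omega$ and obeys the maximum principle \cite[Chapter~8]{GilbargTrudinger}. If $\beta$ is the indicator of an open arc $I$ from $b$ to $b'\neq b$, we take the increasing limit of the solutions with the boundary values
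\begin{equation}\label{eq:approx}
\min\{1,\,n\operatorname{dist}(\,\cdot\,,\partial\Omega\setminus I)\},\qquad n\to\infty.
\end{equation}
Comparison with Lipschitz minorants and majorants shows that this bounded solution attains the values $\beta$ continuously except at $b$ and $b'$. It describes a unit current between point electrodes at $b$ and $b'$.

In both cases, the potential $u$ extends continuously to each open arc on which $\beta$ is constant; see Section~\ref{sec:halfplane}. For point electrodes we can thus define the {\em four-electrode measurement}
\[
R_\sigma(a,a';b,b'):=u(a)-u(a'),\qquad a,a'\in\partial\Omega\setminus\{b,b'\}.
\]

\subsection{Partial forward operator and the main results}

Let $\Gc,\Gv\subset\partial\Omega$ be nonempty and open. The {\em partial forward operator} sends $\sigma$ to the bilinear form
\[
\Lambda_{\Gc,\Gv}(\sigma)\colon(g,h)\mapsto\langle h,\Lambda(\sigma)g\rangle,\qquad g\in L^2_\diamond(\Gc),\ h\in L^2_\diamond(\Gv).
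\]
Knowing this form amounts to knowing the voltage on $\Gv$, up to a constant, for every current applied on $\Gc$.

\begin{definition}
Two sets $\Ec,\Ev\subset\partial\Omega$ are {\em interlaced} if there are four distinct points $p_1,p_2,p_3,p_4$, in this cyclic order, with $p_1,p_3\in\Ev$ and $p_2,p_4\in\Ec$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\Gc,\Gv\subset\partial\Omega$ be nonempty open sets.
\begin{enumerate}[(i)]
\item If $\Gc$ and $\Gv$ are interlaced, then $\Lambda_{\Gc,\Gv}$ is injective on $L^\infty_+(\Omega)$.
\item If they are not interlaced, then for every $\sigma\in L^\infty_+(\Omega)$ there are mutually distinct $\sigma^{(s)}\in L^\infty_+(\Omega)$, $s>0$, such that
\[
\Lambda_{\Gc,\Gv}(\sigma^{(s)})=\Lambda_{\Gc,\Gv}(\sigma)\qquad\text{and}\qquad\|\log\sigma^{(s)}-\log\sigma\|_{L^\infty(\Omega)}=2|\log s| .
\]
\end{enumerate}
\end{theorem}

\begin{example}
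Let $\Omega$ be the unit disk, with $\Gc$ the upper and $\Gv$ the lower open half of the circle. The proof of (ii) shows that all the conductivities
\[
\sigma^{(s)}(z)=\Big(\frac{s+s^{-1}}{2}+\frac{s-s^{-1}}{\pi}\arctan\frac{2\im z}{1-|z|^2}\Big)^{-2},\qquad s>0,
\]
produce the same data as the unit conductivity. If one arbitrarily short closed arc is moved from $\Gc$ to $\Gv$ (its interior being added to $\Gv$), the data determine every conductivity in $L^\infty_+(\Omega)$.
\end{example}

The positive part of Theorem~\ref{thm:main} extends to anisotropic conductivities and to point electrodes.

\begin{theorem}\label{thm:aniso}
Let $\Gc$ and $\Gv$ be interlaced open sets. If two conductivities satisfy $\Lambda_{\Gc,\Gv}(\sigma_1)=\Lambda_{\Gc,\Gv}(\sigma_2)$, then $\sigma_2=F_*\sigma_1$ for a homeomorphism $F$ of $\overline\Omega$ that is quasiconformal in $\Omega$ and fixes every point of $\Gc\cup\Gv$.
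\end{theorem}

\begin{theorem}\label{thm:point}
Let $\Ec,\Ev\subset\partial\Omega$ be interlaced sets without isolated points; they may be countable and disjoint. If $\sigma_1,\sigma_2\in L^\infty_+(\Omega)$ satisfy
\[
R_{\sigma_1}(a,a';b,b')=R_{\sigma_2}(a,a';b,b')
\]
whenever $a,a'\in\Ev$ and $b,b'\in\Ec$ are four distinct points, then $\sigma_1=\sigma_2$.
\end{theorem}

In terms of the log-conductivity of \cite{GHK,HM}, it follows that data fitting is consistent on compact sets of priors.

\begin{corollary}\label{cor:conv}
Let $\Gc$ and $\Gv$ be interlaced open sets and $\kappa\in L^\infty(\Omega)$. Suppose that $\{\kappa_n\}$ is bounded in $L^\infty(\Omega)$ and precompact in $L^1(\Omega)$. If $\Lambda_{\Gc,\Gv}({\rm e}^{\kappa_n})(g,h)\to\Lambda_{\Gc,\Gv}({\rm e}^{\kappa})(g,h)$ for all $g$ and $h$, then $\kappa_n\to\kappa$ in $L^p(\Omega)$ for every $p<\infty$.
\end{corollary}

\begin{remark}
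Open sets with a common point are interlaced, so overlapping data need no separate treatment. For $\Gc=\Gv$ the data form a positive compact operator on $L^2_\diamond(\Gc)$. Its logarithm can be defined spectrally as in \cite{GHK}, and the corresponding logarithmic forward map is injective.
\end{remark}

\section{Rational solutions and their asymptotics}\label{sec:rational}

All our uniqueness results are derived from the following hypothesis on two conductivities $\sigma_1$ and $\sigma_2$. It is in force in this section and the next.

\begin{enumerate}
\item[(H)] The sets $\Ec,\Ev\subset\partial\Omega$ are interlaced and have no isolated points. For every $b\in\Ec$ there are closed arcs $I_n$ shrinking to $b$ and nonzero functions $\beta_n\ge0$, vanishing outside $I_n$, with the following property: the potentials for $\sigma_1$ and $\sigma_2$ whose stream functions have the boundary values $\beta_n$ differ by a constant on $\Ev\setminus I_n$. Here either $\beta_n$ is Lipschitz and $I_n\subset\Ec$, or $\beta_n$ is the indicator of the interior of $I_n$ and the endpoints of $I_n$ lie in $\Ec$.
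\end{enumerate}

Under the assumptions of Theorem~\ref{thm:aniso}, (H) holds for $\Ec=\Gc$ and $\Ev=\Gv$ with any nonnegative Lipschitz bumps $\beta_n$, since their tangential derivatives belong to $L^2_\diamond(\Gc)$. Under those of Theorem~\ref{thm:point}, it holds with the short arcs between $b$ and nearby points of $\Ec$.

\subsection{Transfer to the half-plane}\label{sec:halfplane}

For $j=1,2$, isothermal coordinates and the Riemann mapping theorem give a quasiconformal map $\Psi_j\colon\Omega\to\Hp$ for which $\gamma_j:=(\Psi_j)_*\sigma_j=\sqrt{\det\sigma_j}\circ\Psi_j^{-1}$ is isotropic (see, e.g., \cite{ALP}). It extends to a homeomorphism of $\overline\Omega$ onto $\overline\Hp\cup\{\infty\}$, and the images of three boundary points can be prescribed. If $\sigma_j$ is isotropic, $\Psi_j$ is conformal.

Since $\Ev$ has no isolated points, there are five points $p_0,p_1,p_2,p_3,p_4$ in positive cyclic order with $p_0,p_1,p_3\in\Ev$ and $p_2,p_4\in\Ec$. We normalize
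\[
\Psi_j(p_0)=\infty,\qquad\Psi_j(p_1)=0,\qquad\Psi_j(p_2)=1,
\]
and abbreviate $x^j:=\Psi_j(x)$ for $x\in\partial\Omega$. If $p_0$ or $p_1$ belongs to $\Ec$, we remove it from that set; this does not affect (H).

If $u$ and $v$ satisfy \eqref{eq:stream} for $\sigma_j$, then $f=(u+\ii v)\circ\Psi_j^{-1}$ satisfies $\nabla\im f=\ii\gamma_j\nabla\re f$. Equivalently,
\begin{equation}\label{eq:beltrami}
\bar\partial f=\mu_j\,\overline{\partial f},\qquad\mu_j:=\frac{1-\gamma_j}{1+\gamma_j}.
\end{equation}
We extend $\mu_j$ to $\C$ by $\mu_j(\bar z)=\mu_j(z)$ and fix $\mu_*<1$ with $|\mu_j|\le\mu_*$. The $W^{1,2}_{\rm loc}$ solutions of \eqref{eq:beltrami} on an open set are called {\em $j$-solutions}. They form a real vector space, and the reflection $z\mapsto\overline{f(\bar z)}$ of a $j$-solution is a $j$-solution.

Let $\cX$ be the set of quasiconformal homeomorphisms of the Riemann sphere that fix $0,1,\infty$, commute with complex conjugation, and satisfy $|\bar\partial\chi|\le\mu_*|\partial\chi|$. This set is compact with respect to uniform convergence on the sphere. Its elements preserve $\Hp$ and are increasing on $\R$. By the Stoilow factorization, a nonconstant $j$-solution on $\Hp$ can be written as
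\begin{equation}\label{eq:stoilow}
f=H\circ\chi,\qquad H\text{ holomorphic},\quad\chi\in\cX .
\end{equation}
The same holds for a reflection invariant $j$-solution on the complement of a finite subset of $\R$. See Appendix~\ref{app:beltrami} for these facts.

Suppose that $v$ is bounded and attains the boundary values $\beta$ continuously except at two points at most. Then $\im H$ is the Poisson integral of $\beta\circ\Psi_j^{-1}\circ\chi^{-1}$. Applied to differences, this shows that $\beta$ determines $v$. It also shows, by the reflection principle, that $u$ is continuous up to the arcs where $\beta$ is constant.

\subsection{Definition and basic properties}

We first extract from the data the fields of boundary dipoles.

\begin{lemma}\label{lem:dipole}
For every $b\in\Ec$ and $j=1,2$ there are $\chi_j\in\cX$ and $c_j>0$ such that
\[
P^b_j(z):=\frac{c_j}{\chi_j(b^j)-\chi_j(z)}
\]
is a $j$-solution in $\C\setminus\{b^j\}$, and $P_1^b(a^1)=P_2^b(a^2)$ for all $a\in\Ev\setminus\{b\}$.
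\end{lemma}

\begin{proof}
Let $f_{j,n}=H_{j,n}\circ\chi_{j,n}$ be the $j$-solutions on $\Hp$ that correspond to the boundary values $\beta_n$ in (H), with $n$ so large that $p_0,p_1\notin I_n$. After adjusting the additive constants in the potentials, the Poisson formula gives
\begin{equation}\label{eq:herglotz}
H_{j,n}(\xi)=\int_\R\frac{{\rm d}\rho_{j,n}(t)}{t-\xi},
\end{equation}
where $\rho_{j,n}$ is a nonzero positive measure on the interval $\chi_{j,n}(\Psi_j(I_n))$. This formula extends $f_{j,n}$ to a reflection invariant $j$-solution outside $\Psi_j(I_n)$ that vanishes at $\infty$. Since $p_0\in\Ev$, (H) implies $f_{1,n}(a^1)=f_{2,n}(a^2)$ for $a\in\Ev\setminus I_n$. In particular, the number $f_{j,n}(0)=\int t^{-1}\dd\rho_{j,n}$ is independent of $j$. It is nonzero because the interval does not contain $0$.

Divide both $f_{1,n}$ and $f_{2,n}$ by the absolute value of this number, and pass to a subsequence with $\chi_{j,n}\to\chi_j\in\cX$. The rescaled measures converge to the point mass of size $c_j=|\chi_j(b^j)|$ at $\chi_j(b^j)$. Hence the rescaled solutions converge to $P^b_j$ locally uniformly away from $b^j$. Such limits of $j$-solutions are $j$-solutions.
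\end{proof}

Let $\mathcal V$ be the vector space of finite formal sums $f=c+\sum_{b\in\Ec}c_bP^b$ with real coefficients. Each $f\in\mathcal V$ has two {\em realizations}
\[
f_j:=c+\sum_bc_bP_j^b,\qquad j=1,2 .
\]
If $a\in\Ev$ is not a pole, they have the common real value $f(a):=f_1(a^1)=f_2(a^2)$. For disjoint finite sets $\cA\subset\Ev\setminus\{p_0\}$ and $\cB\subset\Ec$, define
\[
V(\cA,\cB):=\{f\in\mathcal V\mid c_b=0\text{ for }b\notin\cB,\ f(a)=0\text{ for }a\in\cA\}.
\]

\begin{lemma}\label{lem:factor}
If $0\ne f\in V(\cA,\cB)$, then for each $j$ there are $\chi\in\cX$ and a nonzero real polynomial $Q$ of degree at most $|\cB|-|\cA|$ such that
\begin{equation}\label{eq:factor}
f_j(z)=Q(\chi(z))\,\frac{\prod_{a\in\cA}(\chi(z)-\chi(a^j))}{\prod_{b\in\cB}(\chi(z)-\chi(b^j))}.
\end{equation}
Moreover, $\dim V(\cA,\cB)=|\cB|-|\cA|+1$ whenever $|\cA|\le|\cB|$.
\end{lemma}

\begin{proof}
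Write $f_j=H\circ\chi$ as in \eqref{eq:stoilow}, with $\chi$ the identity if $f$ is constant. The function $f_j$ is a continuous self-map of the sphere, finite at $\infty$ and reflection invariant. Thus $H$ is a real rational function that is finite at $\infty$. Near a pole $b^j$, the function $f_j$ differs from the homeomorphism $c_bP_j^b$ by a bounded term. The two have the same winding number along small loops around $b^j$, so the poles of $H$ are simple. This proves \eqref{eq:factor}.

In particular, $V(\cA,\cB)=\{0\}$ if $|\cA|=|\cB|+1$. Any $|\cB|+1$ of the evaluations are therefore linearly independent on the $(|\cB|+1)$-dimensional space $V(\emptyset,\cB)$. As $\Ev$ is infinite, the dimension formula follows.
\end{proof}

\subsection{Solutions of large degree}

The map $\chi$ in \eqref{eq:factor} depends on $f$ and $j$. For solutions of large degree with real zeros, it is close to the identity.

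\begin{lemma}\label{lem:asymp}
Fix $j$ and let $t_n\to\infty$. Let $0\neq f^n\in V(\cA_n,\cB_n)$, where $|\cB_n|-|\cA_n|\le2$, and assume that $f^n_j$ has no zeros in $\Hp$. Suppose that the measures
\[
\varrho_n:=\frac1{t_n}\Big(\sum_{a\in\cA_n}\delta_{a^j}-\sum_{b\in\cB_n}\delta_{b^j}\Big)
\]
are supported in a fixed compact set $K\subset\R$ and converge weakly$^*$ to a finitely supported measure $\varrho\ne0$. Then the maps $\chi_n$ in \eqref{eq:factor} converge to the identity, and
\begin{equation}\label{eq:asymp}
\int\log(\chi_n(z)-\chi_n(x))\dd\varrho_n(x)\to\int\log(z-x)\dd\varrho(x)
\end{equation}
locally uniformly for $z\in\overline\Hp\setminus K$.
\end{lemma}

\begin{proof}
It suffices to identify the limit $\chi$ of an arbitrary convergent subsequence of $\{\chi_n\}$, since \eqref{eq:asymp} follows from $\chi_n\to{\rm id}$. Write the polynomials in \eqref{eq:factor} as $Q_n=q_n\hat Q_n$, where $q_n>0$ and the coefficient vector of $\hat Q_n$ has unit length. We may assume that $\hat Q_n\to\hat Q\ne0$. By the theorem of Hurwitz, $\hat Q$ has no zeros in $\Hp$, so the $\hat Q_n$ have logarithms that are locally uniformly bounded on $\Hp$.

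Consequently, $f^n_j/q_n={\rm e}^{t_n\varphi_n}$, where $\varphi_n$ converges locally uniformly on $\Hp$ to $G\circ\chi$ with
\[
G(\xi)=\int\log(\xi-\chi(x))\dd\varrho(x).
\]
The function $G$ is not constant, because $G'$ has poles. By Lemma~\ref{lem:holomorphic}, $G\circ\chi$ is holomorphic. Hence $\bar\partial\chi=0$ almost everywhere in $\Hp$, and by symmetry in $\C$. Thus $\chi$ is a M\"obius map fixing $0,1,\infty$.
\end{proof}

The first application concerns only anisotropic conductivities, as $\Psi_1=\Psi_2$ for isotropic ones.

\begin{lemma}\label{lem:boundary}
We have $\Psi_1=\Psi_2$ on $\Ec\cup\Ev$.
\end{lemma}

\begin{proof}
Let $b\in\Ec$ and $x\in\Ev\setminus\{p_0,p_1,b\}$. Choose distinct points $a_r\to p_1$ in $\Ev$ and $b_r\to b$ in $\Ec$, within two disjoint closed arcs that avoid $x$ and $p_0$. Let $f^n$ span $V(\{a_r\}_{r\le n},\{b_r\}_{r\le n})$. The polynomial $Q$ in \eqref{eq:factor} is then the constant $f^n(p_0)$, which we normalize to one. By Lemma~\ref{lem:asymp},
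\[
\lim_{n\to\infty}|f^n(x)|^{1/n}=\frac{|x^j|}{|x^j-b^j|},\qquad j=1,2 .
\]
The left-hand side does not depend on $j$, and the maps $\Psi_1$ and $\Psi_2$ order the boundary points in the same way. Hence $x^1/(x^1-b^1)=x^2/(x^2-b^2)$. The choice $b=p_2$ gives $x^1=x^2$ on $\Ev$, and then the same identity gives $b^1=b^2$ on $\Ec$.
\end{proof}

From now on, $\Ec$ and $\Ev$ are identified with their common images in $\R\cup\{\infty\}$.

\section{A lattice of solutions and its argument principle}\label{sec:lattice}

\subsection{Definition and basic properties}

Let $x_\nu:=\Psi_j(p_\nu)$, so that $x_1<x_2<x_3<x_4$. Fix disjoint compact intervals $K_\nu$ centered at $x_\nu$, and sequences of distinct points $x_{\nu,r}\in K_\nu$, $r\in\N$, that converge to $x_\nu$. These points are taken from $\Ev$ for odd $\nu$ and from $\Ec$ for even $\nu$.

We call $d\in\Z^4$ {\em admissible} if $d_1,d_3\ge0$ and $d_2,d_4\le0$. We write $\Sigma d$ for the sum of its components and $e_1,\dots,e_4$ for the standard basis. For admissible $d$, let $V(d):=V(\cA,\cB)$, where $\cA\cup\cB$ consists of the first $|d_\nu|$ points of the $\nu$th sequence, the odd sequences contributing to $\cA$ and the even ones to $\cB$. Then $\dim V(d)=1-\Sigma d$ for $\Sigma d\le0$. Passing from $d$ to $d+e_\nu$ either imposes one more zero or removes one pole, at a point of $K_\nu$. In particular, $V(d+e_\nu)\subset V(d)$.

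If $m$ is admissible and $\Sigma m=0$, then $V(m)$ is spanned by an element $F^m$ with $F^m(\infty)=1$. Its realizations are given by \eqref{eq:factor} with $Q=1$, and they have the continuous arguments
\begin{equation}\label{eq:theta}
\theta^m_j(z):=\sum_{a\in\cA}\arg(\chi(z)-\chi(a))-\sum_{b\in\cB}\arg(\chi(z)-\chi(b)),\qquad z\in\Hp .
\end{equation}

\begin{lemma}\label{lem:signs}
Let $d$ be admissible.
\begin{enumerate}[(i)]
\item If $\Sigma d=-1$, then $f\mapsto f_j(z)$ is a bijection from $V(d)$ onto $\C$ for all $z\in\Hp$ and $j=1,2$.
\item If $\Sigma d=-1$, and $d+e_\nu$ and $d+e_{\nu'}$ are admissible with $\nu<\nu'$, then
\[
0<\theta_j^{d+e_{\nu'}}-\theta_j^{d+e_\nu}<\pi\qquad\text{in }\Hp,\quad j=1,2 .
\]
\item Let $\Sigma d=-2$. For those $\nu$ for which $d+e_\nu$ is admissible, there are linear functionals $\ell_\nu$ on $V(d)$ with kernels $V(d+e_\nu)$ and the following property. If $0\ne f\in V(d)$ and $f_1$ or $f_2$ has a zero in $\Hp$, then the numbers $\ell_\nu(f)$ are either all positive or all negative.
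\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the real polynomial $Q$ in \eqref{eq:factor} has degree at most one, so it has no zeros in $\Hp$. Thus the map is injective, and the dimensions agree.

By (i), the difference in (ii) takes no value in $\pi\Z$. By \eqref{eq:theta}, it has the boundary value $\pi$ at real points lying between $K_\nu$ and $K_{\nu'}$ and outside $K_1\cup\dots\cup K_4$. It has the boundary value $0$ at large real points. Since $\Hp$ is connected, its range lies in $(0,\pi)$.

In (iii), the subspace $V(d+e_\nu)$ is the kernel of the evaluation at a point $a$ if $\nu$ is odd, and of a coefficient $c_b$ if $\nu$ is even. If $f_j$ vanishes somewhere in $\Hp$, then $Q$ is a quadratic with a constant sign $\varepsilon$ on $\R$. By \eqref{eq:factor}, the sign of $f_j$ at $x\in\R\setminus(\cA\cup\cB)$ is $\varepsilon(-1)^{N(x)}$, where $N(x)$ counts the points of $\cA\cup\cB$ to the right of $x$. Moreover, every $b\in\cB$ is a pole, and the sign of $c_b$ is opposite to that of $f_j$ immediately to the right of $b$. Thus each of the functionals takes at $f$ a value whose sign is $\varepsilon$ times a sign independent of $f$ and $j$. Multiplying the functionals by these fixed signs gives the $\ell_\nu$.
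\end{proof}

We next spread the two-dimensional spaces $V(d)$ over the plane. For $k=(k_1,k_2)\in\Z^2$ with $k_1+k_2$ odd, set $n(k):=\max\{|k_1|,|k_2|-1\}$ and
\begin{equation}\label{eq:label}
d(k):=\tfrac12\big(n(k)+k_1,\ k_2-n(k)-1,\ n(k)-k_1,\ -k_2-n(k)-1\big).
\end{equation}
Since $n(k)\equiv k_1\pmod 2$, the {\em label} $d=d(k)$ is an admissible integer vector. It satisfies
\begin{equation}\label{eq:labelprop}
\Sigma d=-1,\qquad d_1+d_3=n(k),\qquad k_1+\ii k_2=d_1+\ii d_2-d_3-\ii d_4 .
\end{equation}

These points $k$ are the vertices of the tiling of the plane by the squares with corners $o\pm1$ and $o\pm\ii$, where $o\in\Z^2$ has an even coordinate sum. Along each side of a square, $n(k)$ changes by exactly one. Hence $n(k)$ has equal values at the ends of at least one diagonal. We cut each square along one such diagonal and obtain a triangulation of the plane.

\begin{lemma}\label{lem:triang}
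The labels at the ends of an edge are of the form $d+e_\nu$ and $d+e_{\nu'}$, where $\nu\neq\nu'$, $\Sigma d=-2$, and both $d$ and $d+e_\nu+e_{\nu'}$ are admissible. Every triangle is of one of the following types, with $\nu_1<\nu_2<\nu_3$:
\begin{enumerate}
\item[(I)] Its labels are $d+e_{\nu_1}$, $d+e_{\nu_2}$, $d+e_{\nu_3}$, in counterclockwise order, with $d$ admissible.
\item[(II)] Its labels are $m-e_{\nu_1}$, $m-e_{\nu_2}$, $m-e_{\nu_3}$, with $m$ admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
We use \eqref{eq:labelprop}. Along a side of a square, exactly one of $d_1,d_3$ changes by $\pm1$, and exactly one of $d_2,d_4$ changes by the opposite amount. Along a chosen diagonal, the label changes by $\pm(e_1-e_3)$ or $\pm(e_2-e_4)$. So the labels of adjacent vertices differ by a vector $e_\nu-e_{\nu'}$.

If the difference of two distinct vectors of this form is again of this form, then they share either the positive or the negative index. Applied to two edges issuing from a vertex of a triangle, this gives the two types. All the vectors claimed to be admissible are componentwise minima or maxima of labels, and are thus admissible. Finally, the vertices of a triangle of type I are translates of $\ii^{\nu_1-1},\ii^{\nu_2-1},\ii^{\nu_3-1}$ by \eqref{eq:labelprop}, which gives their orientation.
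\end{proof}

By \eqref{eq:label}, the triangles in the square centered at the origin are of type I with $d=(0,-1,0,-1)$. The triangle with the vertices $(r+1,0)$ and $(r,\pm1)$ is of type I for every even $r\ge2$.

\subsection{The comparison map}

Fix $c\in\C$ with $|c|=1$ and $\re c>0$. Let $z,w\in\Hp$. By Lemma~\ref{lem:signs}(i), for each vertex $k$ there is a unique $\zeta=\zeta(k;z,w)\in\C$ such that
\begin{equation}\label{eq:zeta}
\re\big(c f_2(w)\big)=\re\big(\bar\zeta f_1(z)\big)
\end{equation}
for all $f\in V(d(k))$. We extend $\zeta$ affinely in $k$ over each triangle. The result is continuous on $\R^2\times\Hp\times\Hp$.

\begin{lemma}\label{lem:zeta}
Fix $z,w\in\Hp$.
\begin{enumerate}[(i)]
\item Let $k$ lie on an edge or in a triangle of type I, and let $d$ be as in Lemma~\ref{lem:triang}. Then \eqref{eq:zeta} holds on a two-dimensional subspace $W\subset V(d)$ whose nonzero elements have no zeros in $\Hp$, in either realization.
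\item A triangle of type II is mapped by $\zeta$ into a line.
\item For a triangle of type I, choose $0\ne f^0\in V(d)$ with $f^0_1(z)=0$. If $\re(cf^0_2(w))=0$, then $\zeta$ is constant on the triangle and \eqref{eq:zeta} holds for all $f\in V(d)$. Otherwise, $\zeta$ is injective and orientation preserving on the triangle.
\item The map $\zeta$ has no zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an edge or a triangle of type I. An element $f^0$ as in (iii) exists because $\dim V(d)=3$, and we can assume that $\ell_\nu(f^0)>0$ by Lemma~\ref{lem:signs}(iii). Let $\zeta_\nu$ be the value of $\zeta$ at the vertex labeled $d+e_\nu$. The difference of the two sides of \eqref{eq:zeta} at this vertex vanishes on the kernel of $\ell_\nu$, so it is a multiple of $\ell_\nu$. The multiple is found by evaluating at $f^0$. For a convex combination $\zeta=\sum s_\nu\zeta_\nu$, we obtain
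\begin{equation}\label{eq:convex}
\re\big(cf_2(w)\big)-\re\big(\bar\zeta f_1(z)\big)=\re\big(cf^0_2(w)\big)\sum_\nu s_\nu\frac{\ell_\nu(f)}{\ell_\nu(f^0)},\qquad f\in V(d).
\end{equation}
By Lemma~\ref{lem:signs}(iii), the kernel $W$ of the sum on the right has the properties stated in (i).

If $V(m)$ is contained in the spaces at two vertices, with $\Sigma m=0$, then \eqref{eq:zeta} for $f=F^m$ shows that the difference of the two values of $\zeta$ is perpendicular to $F^m_1(z)$. This proves (ii).

The first assertion of (iii) follows from \eqref{eq:convex}. If $\re(cf_2^0(w))\neq0$, the three values $\zeta_{\nu_\alpha}$ are distinct, because the functionals $\ell_{\nu_\alpha}$ have distinct kernels. Write $\theta_{\alpha\beta}:=\theta_1^m(z)$ for $m=d+e_{\nu_\alpha}+e_{\nu_\beta}$. Then
\[
\zeta_{\nu_\beta}-\zeta_{\nu_\alpha}=\ii\,r_{\alpha\beta}\,{\rm e}^{\ii\theta_{\alpha\beta}},\qquad r_{\alpha\beta}\in\R\setminus\{0\},\quad 1\le\alpha<\beta\le3 .
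\]
Applying Lemma~\ref{lem:signs}(ii) at the three vertices gives $\theta_{12}<\theta_{13}<\theta_{23}<\theta_{12}+\pi$. The identity
\[
r_{13}{\rm e}^{\ii\theta_{13}}=r_{12}{\rm e}^{\ii\theta_{12}}+r_{23}{\rm e}^{\ii\theta_{23}}
\]
therefore forces $r_{12}$ and $r_{23}$ to have the same sign. The signed area of the image triangle is $\frac12r_{12}r_{23}\sin(\theta_{23}-\theta_{12})>0$, which proves (iii).

In the situation of (i), the map $f\mapsto f_2(w)$ sends $W$ onto $\C$, so $\zeta\ne0$. By (ii), every value of $\zeta$ on a triangle of type II is also taken on one of its edges. This proves (iv).
\end{proof}

Since $\R^2\times\Hp\times\Hp$ is simply connected, $\zeta$ has a continuous logarithm $\Phi(k;z,w)$, which we call the {\em comparison map}. To describe its behavior for large $k$, put $|k|_\infty:=\max\{|k_1|,|k_2|\}$ and
\begin{align*}
D(k)&:=\tfrac12\big(|k|_\infty+k_1,\ k_2-|k|_\infty,\ |k|_\infty-k_1,\ -k_2-|k|_\infty\big),\\
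\Theta(k;z,w)&:=\sum_{\nu=1}^4D_\nu(k)\big(\log(w-x_\nu)-\log(z-x_\nu)\big).
\end{align*}
Both functions are positively homogeneous of degree one in $k$, and $d(k)-D(k)$ is bounded on the vertices.

\begin{proposition}\label{prop:asymp}
As $|k|\to\infty$ along the edges of the triangulation,
\[
\overline{\Phi(k;z,w)}=\Theta(k;z,w)+o(|k|),
\]
uniformly for $z$ and $w$ in compact subsets of $\Hp$.
\end{proposition}

\begin{proof}
It is enough to prove the claim along a subsequence of any sequence $(k_n,z_n,w_n)$ with $t_n:=|k_n|\to\infty$, $k_n/t_n\to k_*$, and $z_n,w_n$ in a compact set. If $d^n$ is admissible and $d^n-D(k_n)$ is bounded, then the measures $\varrho_n$ of Lemma~\ref{lem:asymp} associated with $V(d^n)$ converge to $\varrho=\sum_\nu D_\nu(k_*)\delta_{x_\nu}\ne0$. They are supported in $K=K_1\cup\dots\cup K_4$.

{\em Real part.} Let $W$ be as in Lemma~\ref{lem:zeta}(i). Choosing $f\in W$ with $f_1(z)=\zeta$ in \eqref{eq:zeta} gives $|\zeta|\le|f_2(w)/f_1(z)|$. Choosing $f\in W$ with $cf_2(w)=1$ gives $|\zeta|\ge|f_2(w)/f_1(z)|$. It thus suffices to show that
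\begin{equation}\label{eq:modulus}
\log\big|f^n_2(w_n)/f^n_1(z_n)\big|=\re\Theta(k_n;z_n,w_n)+o(t_n)
\end{equation}
along a subsequence, for any nonzero elements $f^n$ of the corresponding spaces $W$.

Write the polynomials in \eqref{eq:factor} as $q_{j,n}\hat Q_{j,n}$ with $\hat Q_{j,n}\to\hat Q_j\neq0$, as in the proof of Lemma~\ref{lem:asymp}. By that lemma,
\[
\log|f^n_j(z)|=\log q_{j,n}+t_n\int\log|z-x|\dd\varrho(x)+o(t_n)
\]
locally uniformly in $\Hp$, and also at each point of $\R\setminus K$ that is not a root of $\hat Q_j$. The set $\Ev$ accumulates at $\infty$, so it contains a point of $\R\setminus K$ that is not a root of $\hat Q_1\hat Q_2$. There the two realizations agree, whence $\log(q_{1,n}/q_{2,n})=o(t_n)$. This yields \eqref{eq:modulus}.

{\em Imaginary part.} To each edge we attach the vector $m=d+e_\nu+e_{\nu'}$ from Lemma~\ref{lem:triang}. Then \eqref{eq:zeta} holds for $f=F^m$ along the whole edge. Assume first that $\re(cF^m_2(w))\ne0$ for all $m$. Such points $w$ are dense by Baire's theorem, since $F^0=1$ and the other $F^m_2$ are open maps.

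The angle $\phi^m:=\arg c+\theta^m_2(w)$, with $|\arg c|<\pi/2$, lies in an open interval $J^m$ between consecutive zeros of the cosine. By \eqref{eq:zeta}, the cosine of
\[
\psi^m:=\theta_1^m(z)-\arg\zeta
\]
has the same sign as that of $\phi^m$. Hence there is a unique branch of $\arg\zeta$ on the edge for which $\psi^m\in J^m$, and this branch is continuous.

We claim that these branches agree at the vertices. Let $m\ne m'$ belong to two edges that meet at a vertex, and compute both $\psi^m$ and $\psi^{m'}$ at that vertex with the branch of the first edge. By Lemma~\ref{lem:signs}(ii), the differences $\phi^{m'}-\phi^m$ and $\psi^{m'}-\psi^m$ lie either both in $(0,\pi)$ or both in $(-\pi,0)$. So $\phi^{m'}$ and $\psi^{m'}$ lie in $J^m$ or in one and the same adjacent interval. As their cosines have the same sign, they lie in the same interval. Thus $\psi^{m'}\in J^{m'}$, as claimed.

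We have constructed a continuous branch of $\arg\zeta$ on the union of the edges, which is connected. It therefore differs from $\im\Phi$ by a constant. Since $|\psi^m-\phi^m|<\pi$, the oscillation of
\[
\im\Phi(k;z,w)-\theta^m_1(z)+\theta^m_2(w)
\]
over all edges is at most $2\pi$. By continuity, this holds for every $w$. Evaluating on one fixed edge shows that the displayed quantity is bounded, locally uniformly in $z$ and $w$. Finally, \eqref{eq:theta} and Lemma~\ref{lem:asymp} give $\theta^m_2(w_n)-\theta^m_1(z_n)=\im\Theta(k_n;z_n,w_n)+o(t_n)$ for the vectors $m$ attached to the edges containing $k_n$. This completes the proof.
\end{proof}

\subsection{Degree of the comparison map}

We now count preimages under the comparison map, first in $k$ and then in $w$.

\begin{proposition}\label{prop:injective}
If $z\ne w$, then the images of two distinct triangles under $\Phi(\,\cdot\,;z,w)$ have no common interior point.
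\end{proposition}

\begin{proof}
Consider the curve $\lambda(x):=\log(w-x)-\log(z-x)$, $x\in\R$, which is closed since $\lambda(\pm\infty)=0$. The argument of
\[
\lambda'(x)=\frac{w-z}{(w-x)(z-x)}
\]
is strictly decreasing, and its total decrease is $2\pi$. Hence the curve is strictly convex. Since $x_1<x_2<x_3<x_4$, the chord from $\lambda(x_1)$ to $\lambda(x_3)$ crosses the chord from $\lambda(x_2)$ to $\lambda(x_4)$ transversally at an interior point of both. For $|k|_\infty=1$,
\[
\Theta(k;z,w)=\Big(\frac{1+k_1}2\lambda(x_1)+\frac{1-k_1}2\lambda(x_3)\Big)-\Big(\frac{1-k_2}2\lambda(x_2)+\frac{1+k_2}2\lambda(x_4)\Big).
\]
The right-hand side is an invertible affine function of $k$ that vanishes in the open square $|k|_\infty<1$. By homogeneity, $\Theta$ has no zeros in $\R^2\setminus\{0\}$, and its winding number along loops that encircle the origin once is $\pm1$.

For odd $r$, the square $|k_1|+|k_2|\le r$ is a union of triangles. By Proposition~\ref{prop:asymp}, for any $\eta\in\C$ the winding number of $\Phi-\eta$ along its boundary is $\pm1$ once $r$ is large.

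The image under $\Phi$ of the union of all edges is a null set. If $\eta$ lies outside it, the above winding number is the sum of the winding numbers along the boundaries of the triangles. By Lemma~\ref{lem:zeta}, on each triangle $\Phi$ is either an orientation preserving homeomorphism onto its image, or it takes only values that are also taken on the edges. So a triangle contributes $1$ if its image contains $\eta$, and $0$ otherwise. Consequently, almost every $\eta$ lies in the image of exactly one triangle.
\end{proof}

\begin{proposition}\label{prop:diagonal}
For every $z\in\Hp$, the map $\zeta(\,\cdot\,;z,z)$ is constant on each triangle of type I.
\end{proposition}

\begin{proof}
Suppose that it is not constant on a triangle $\Delta_0$ of type I. By Lemma~\ref{lem:zeta}(iii), $\Phi(\,\cdot\,;z,z)$ then has winding number one along $\partial\Delta_0$ about some $\eta\in\C$. By continuity, there are open disks $U\Subset\Hp$ centered at $z$ and $B$ centered at $\eta$ such that
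\begin{equation}\label{eq:cover}
B\subset\Phi(\Delta_0;z,w)\qquad\text{for all }w\in U .
\end{equation}

The function $w\mapsto\Theta((1,0);z,w)$ is holomorphic and nonconstant, and it vanishes at $w=z$. After shrinking $U$, it has no zeros on $\partial U$, and hence a nonzero winding number along $\partial U$. Let $k=(r+1,0)$ with $r$ even and large. By Proposition~\ref{prop:asymp}, $w\mapsto\Phi(k;z,w)-\eta$ has a nonzero winding number along $\partial U$ as well. Therefore the open set
\[
U':=\{w\in U\mid\Phi(k;z,w)\in B\}
\]
is nonempty.

The point $k$ is a vertex of a triangle $\Delta_1\ne\Delta_0$ of type I. The element $f^0$ associated with $\Delta_1$ and $z$ in Lemma~\ref{lem:zeta}(iii) is not constant, so $f_2^0$ is an open map. We can thus choose $w\in U'\setminus\{z\}$ with $\re(cf^0_2(w))\ne0$. For this $w$, the map $\Phi$ is a homeomorphism on $\Delta_1$ and sends the vertex $k$ into $B$. The image of $\Delta_1$ then contains a nonempty open subset of $B$. Together with \eqref{eq:cover}, this contradicts Proposition~\ref{prop:injective}.
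\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proposition}\label{prop:final}
Hypothesis {\rm (H)} implies that $\gamma_1=\gamma_2$ almost everywhere in $\Hp$.
\end{proposition}

\begin{proof}
We apply Proposition~\ref{prop:diagonal} and Lemma~\ref{lem:zeta}(iii) to a triangle in the square centered at the origin, with $c=1$ and with $c={\rm e}^{\ii\pi/4}$. The associated space is $V_0:=V((0,-1,0,-1))=\operatorname{span}\{1,P,P'\}$, where $P$ and $P'$ are two of the dipoles $P^b$. We find that for each $z\in\Hp$ there is a real-linear map of $\C$ that sends $f_1(z)$ to $f_2(z)$ for all $f\in V_0$. This map fixes $1$, and we denote the image of $\ii$ by $\tau(z)+\ii\rho(z)$. Writing $f_j=u_j+\ii v_j$, we have
\[
u_2=u_1+\tau v_1,\qquad v_2=\rho v_1,\qquad f\in V_0 .
\]
The functions $y:=\im P_1$ and $y':=\im P_1'$ are positive in $\Hp$. Taking $f=P$ therefore shows that $\tau$ and $\rho$ are continuous and belong to $W^{1,2}_{\rm loc}(\Hp)$.

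Now use $\nabla v_j=\ii\gamma_j\nabla u_j$. Outside a null set, which by linearity can be ch independently of $f\in V_0$, the product rule gives
\begin{equation}\label{eq:product}
\rho\nabla v_1+v_1\nabla\rho=\Big(\frac{\gamma_2}{\gamma_1}+\ii\gamma_2\tau\Big)\nabla v_1+\ii\gamma_2v_1\nabla\tau .
\end{equation}

The quotient $y/y'$ is not constant, since $y$ is unbounded near the pole of $P_1$ and tends to zero at that of $P_1'$, while $y'$ behaves in the opposite way. Both $y$ and $y'$ solve \eqref{eq:dual} with the coefficient $1/\gamma_1$, so the quotient solves
\[
\nabla\cdot\big(\gamma_1^{-1}(y')^2\,\nabla(y/y')\big)=0 .
\]
This equation is locally uniformly elliptic. Hence $\nabla(y/y')\ne0$ almost everywhere; see Appendix~\ref{app:beltrami}. At such a point $z$, the element $f=y'(z)P-y(z)P'$ satisfies $v_1(z)=0$ and $\nabla v_1(z)\ne0$. Thus \eqref{eq:product} yields $\rho=\gamma_2/\gamma_1+\ii\gamma_2\tau$ almost everywhere. It follows that $\tau=0$ and $\gamma_2=\rho\gamma_1$. Returning to \eqref{eq:product} with $f=P$, we get $\nabla\rho=0$, so $\rho$ is constant.

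To determine this constant, take one of the functions $\beta_n$ in (H) with $p_0,p_1\notin I_n$. By Lemma~\ref{lem:boundary}, the two stream functions have the same boundary values in the half-plane. They solve the same equation because $\gamma_2/\gamma_1$ is constant, so they coincide. The corresponding potentials then satisfy $\nabla u_1=\rho\nabla u_2$. On the other hand, $u_1(0)-u_1(\infty)=u_2(0)-u_2(\infty)$ by (H), and this number is nonzero by \eqref{eq:herglotz}. Hence $\rho=1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}(i), \ref{thm:aniso} and \ref{thm:point}]
In each case (H) holds, as noted after its statement. Let $F:=\Psi_2^{-1}\circ\Psi_1$. By Proposition~\ref{prop:final}, $F_*\sigma_1=\sigma_2$. By Lemma~\ref{lem:boundary}, $F$ fixes $\Ec\cup\Ev$ pointwise. If $\sigma_1$ and $\sigma_2$ are isotropic, then $\Psi_1$ and $\Psi_2$ are conformal maps with the same normalization, and $F$ is the identity.
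\end{proof}

For the remaining proofs we use a simple continuity property. If the conductivities $\sigma_n$ have common ellipticity bounds and converge to $\sigma$ almost everywhere, then the solutions of \eqref{eq:var} satisfy
\begin{equation}\label{eq:cont}
\|\nabla(u_n-u)\|_{L^2(\Omega)}\le C\|(\sigma_n-\sigma)\nabla u\|_{L^2(\Omega)}\to0 .
\end{equation}
In particular, $\langle h,\Lambda(\sigma_n)g\rangle\to\langle h,\Lambda(\sigma)g\rangle$ for all $g$ and $h$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Identify the complement in $\partial\Omega$ of one point of $\Gv$ with $\R$. The open sets $\Gc$ and $\Gv$ are disjoint, as they are not interlaced, so $\Gc$ is bounded in $\R$. Let $I$ be the smallest open interval containing $\Gc$. A point of $\Gv$ in $I$ would make the sets interlaced. Thus $\Gv$ is contained in the open arc $I':=\partial\Omega\setminus\overline I$.

Let $v_n$ solve \eqref{eq:dual} with the boundary values \eqref{eq:approx}, and let $v_I:=\lim v_n$. For $s>0$, define
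\[
\omega_n:=s\,v_n+s^{-1}(1-v_n),\qquad\omega:=s\,v_I+s^{-1}(1-v_I),\qquad\sigma^{(s)}:=\sigma/\omega^2 .
\]
The values of $\omega_n$ and $\omega$ lie between $s$ and $s^{-1}$, and $\omega$ tends to $s$ at the points of $I$. Hence the conductivities $\sigma^{(s)}$ are distinct, and they lie at the stated distance from $\sigma$.

By density, it suffices to compare the data for bounded $g\in L^2_\diamond(\Gc)$ and $h\in L^2_\diamond(\Gv)$ whose supports are compact subsets of $I$ and $I'$, respectively. Their stream functions $v_g$ and $v_h$ for $\sigma$ can be normalized so that the traces are Lipschitz and compactly supported in $I$ and $I'$, respectively. For large $n$, the trace of $\omega_n$ equals $s$ on the first of these supports and $s^{-1}$ on the second. Therefore $sv_g/\omega_n$ has the same trace as $v_g$, and $s^{-1}v_h/\omega_n$ has the same trace as $v_h$.

For $\phi,\psi\in H^1(\Omega)\cap L^\infty(\Omega)$, a direct calculation gives
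\[
\int_\Omega\frac{\omega_n^2}{\sigma}\,\nabla\frac{\phi}{\omega_n}\cdot\nabla\frac{\psi}{\omega_n}\dd x=\int_\Omega\frac1\sigma\nabla\phi\cdot\nabla\psi\dd x-\int_\Omega\frac1\sigma\nabla\omega_n\cdot\nabla\frac{\phi\psi}{\omega_n}\dd x .
\]
Since $\omega_n$ solves \eqref{eq:dual}, the last integral vanishes whenever $\phi\psi$ has zero trace. Taking $\psi$ with zero trace shows that $sv_g/\omega_n$ and $s^{-1}v_h/\omega_n$ are the stream functions of $g$ and $h$ for the conductivity $\sigma/\omega_n^2$. Taking $\phi=v_g$ and $\psi=v_h$ and using \eqref{eq:form}, we then obtain
\[
\langle h,\Lambda(\sigma/\omega_n^2)g\rangle=\langle h,\Lambda(\sigma)g\rangle .
\]
The claim follows from \eqref{eq:cont} as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conv}]
Every subsequence of $\{\kappa_n\}$ has a further subsequence that converges almost everywhere to some $\tilde\kappa\in L^\infty(\Omega)$. By \eqref{eq:cont}, ${\rm e}^{\tilde\kappa}$ and ${\rm e}^\kappa$ give the same data, and so $\tilde\kappa=\kappa$ by Theorem~\ref{thm:main}(i). Dominated convergence completes the proof.
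\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} says that the placement of current and voltage electrodes affects uniqueness only through their cyclic order. It gives no information on stability, which should depend strongly on the lengths of the arcs. An estimate would require a rate in Lemma~\ref{lem:asymp}, and hence some a priori regularity of the conductivity.

Simple connectivity was used in the factorization \eqref{eq:factor}, and we have not treated domains with holes. Nor have we treated disjoint data for the Dirichlet-to-Neumann map. Those data do not contain the differences between the two observation arcs on which our lattice relies.

\appendix

\section{On solutions of the Beltrami equation}\label{app:beltrami}

The following facts can be found in \cite[Chapters~3 and~5]{AIM}.

Let $U\subset\C$ be a domain, and let $f\in W^{1,2}_{\rm loc}(U)$ be nonconstant with $|\bar\partial f|\le\mu_*|\partial f|$. Then $f$ is continuous and open, and $\partial f\ne0$ almost everywhere. If $\chi$ is quasiconformal and has the same Beltrami coefficient $\bar\partial f/\partial f$ on $U$, then $f\circ\chi^{-1}$ is holomorphic. Locally bounded families of such maps are bounded in $W^{1,2}_{\rm loc}(U)$ by the Caccioppoli inequality. In particular, locally uniform limits of solutions of \eqref{eq:beltrami} are solutions. Applying these facts locally to $u+\ii v$ shows that the gradient of a nonconstant solution of a locally uniformly elliptic equation \eqref{eq:intro} is nonzero almost everywhere.

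Every measurable function bounded in modulus by $\mu_*<1$ is the Beltrami coefficient of a unique quasiconformal homeomorphism of the sphere fixing $0,1,\infty$, and these homeomorphisms form a compact family. If the coefficient is invariant under the reflection in $\R$, uniqueness implies that the homeomorphism commutes with complex conjugation. Extending $\bar\partial f/\partial f$ by reflection thus gives \eqref{eq:stoilow}.

The next lemma is the source of the asymptotics in Section~\ref{sec:rational}. It is a local counterpart of the subexponential growth theorem in \cite{AP}, and it admits a short direct proof.

\begin{lemma}\label{lem:holomorphic}
Let $\mu$ be real and measurable with $|\mu|\le\mu_*<1$ on an open set $U$, and let $t_n\to\infty$. Suppose that $\varphi_n\in W^{1,2}_{\rm loc}(U)\cap C(U)$ converge to $\varphi$ locally uniformly, and that $f_n={\rm e}^{t_n\varphi_n}$ satisfy $\bar\partial f_n=\mu\,\overline{\partial f_n}$. Then $\varphi$ is holomorphic.
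\end{lemma}

\begin{proof}
Since $|\bar\partial\varphi_n|\le\mu_*|\partial\varphi_n|$, the sequence $\{\varphi_n\}$ is bounded in $W^{1,2}_{\rm loc}(U)$. Let $\tilde\mu$ be smooth with $|\tilde\mu|\le\mu_*$, and define
\[
\psi_n:=\varphi_n+\frac1{t_n}\operatorname{Log}\big(1-\tilde\mu\,\overline{f_n}/f_n\big),
\]
where $\operatorname{Log}$ is the principal branch. Then $\psi_n\to\varphi$ locally uniformly, and $t_n\psi_n$ is a logarithm of $f_n-\tilde\mu\overline{f_n}$. Hence
\[
\bar\partial\psi_n=\frac{(\mu-\tilde\mu)\,\overline{\partial f_n}-\overline{f_n}\,\bar\partial\tilde\mu}{t_n(f_n-\tilde\mu\overline{f_n})},
\qquad\text{so that}\qquad
|\bar\partial\psi_n|\le\frac{|\mu-\tilde\mu|\,|\partial\varphi_n|+t_n^{-1}|\bar\partial\tilde\mu|}{1-\mu_*}.
\]
Testing against $\eta\in C_c^\infty(U)$ and letting $n\to\infty$, we get
\[
\Big|\int_U\varphi\,\bar\partial\eta\dd x\Big|\le C\,\|\mu-\tilde\mu\|_{L^2(\operatorname{supp}\eta)},
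\]
with $C$ independent of $\tilde\mu$. Mollifications of $\mu$ make the right-hand side arbitrarily small. Thus $\bar\partial\varphi=0$ in the sense of distributions, and $\varphi$ is holomorphic by Weyl's lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIM}
K.~Astala, T.~Iwaniec, and G.~Martin.
\newblock {\em Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}.
\newblock Princeton University Press, 2009.

\bibitem{ALP}
K.~Astala, M.~Lassas, and L.~P\"aiv\"arinta.
\newblock Calder\'on's inverse problem for anisotropic conductivity in the plane.
\newblock {\em Comm. Partial Differential Equations}, 30:207--224, 2005.

\bibitem{AP}
K.~Astala and L.~P\"aiv\"arinta.
\newblock Calder\'on's inverse conductivity problem in the plane.
\newblock {\em Ann. of Math.}, 163:265--299, 2006.

\bibitem{Calderon}
A.-P. Calder\'on.
\newblock On an inverse boundary value problem.
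\newblock In {\em Seminar on Numerical Analysis and its Applications to Continuum Physics}, pages 65--73. Soc. Brasil. Mat., Rio de Janeiro, 1980.

\bibitem{DKN}
T.~Daud\'e, N.~Kamran, and F.~Nicoleau.
\newblock A survey of non-uniqueness results for the anisotropic Calder\'on problem with disjoint data.
\newblock arXiv:1803.00910, 2018.

\bibitem{GHK}
H.~Garde, N.~Hyv\"onen, and T.~Kuutela.
\newblock On regularity of the logarithmic forward map of electrical impedance tomography.
\newblock arXiv:1904.06926, 2019.

\bibitem{GilbargTrudinger}
D.~Gilbarg and N.~S. Trudinger.
\newblock {\em Elliptic Partial Differential Equations of Second Order}.
\newblock Springer, second edition, 1983.

\bibitem{GT}
C.~Guillarmou and L.~Tzou.
\newblock Calder\'on inverse problem with partial data on Riemann surfaces.
\newblock {\em Duke Math. J.}, 158:83--120, 2011.

\bibitem{HM}
N.~Hyv\"onen and L.~Mustonen.
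\newblock Generalized linearization techniques in electrical impedance tomography.
\newblock {\em Numer. Math.}, 140:95--120, 2018.

\bibitem{HPS}
N.~Hyv\"onen, P.~Piiroinen, and O.~Seiskari.
\newblock Point measurements for a Neumann-to-Dirichlet map and the Calder\'on problem in the plane.
\newblock {\em SIAM J. Math. Anal.}, 44:3526--3536, 2012.

\bibitem{IUY10}
O.~Yu. Imanuvilov, G.~Uhlmann, and M.~Yamamoto.
\newblock The Calder\'on problem with partial data in two dimensions.
\newblock {\em J. Amer. Math. Soc.}, 23:655--691, 2010.

\bibitem{IUY11}
O.~Yu. Imanuvilov, G.~Uhlmann, and M.~Yamamoto.
\newblock Inverse boundary value problem by measuring Dirichlet data and Neumann data on disjoint sets.
\newblock {\em Inverse Problems}, 27:085007, 2011.

\bibitem{IUY15}
O.~Yu. Imanuvilov, G.~Uhlmann, and M.~Yamamoto.
\newblock The Neumann-to-Dirichlet map in two dimensions.
\newblock {\em Adv. Math.}, 281:578--593, 2015.

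\bibitem{KS}
C.~Kenig and M.~Salo.
\newblock Recent progress in the Calder\'on problem with partial data.
\newblock {\em Contemp. Math.}, 615:193--222, 2014.

\bibitem{Kenyon}
R.~Kenyon.
\newblock The Laplacian and Dirac operators on critical planar graphs.
\newblock {\em Invent. Math.}, 150:409--439, 2002.

\bibitem{KenyonSheffield}
R.~Kenyon and S.~Sheffield.
\newblock Dimers, tilings and trees.
\newblock {\em J. Combin. Theory Ser. B}, 92:295--317, 2004.

\bibitem{Nachman}
A.~I. Nachman.
\newblock Global uniqueness for a two-dimensional inverse boundary value problem.
\newblock {\em Ann. of Math.}, 143:71--96, 1996.

\bibitem{OAI2}
OpenAI.
\newblock Nonuniqueness for bounded measurable scalar conductivities in three dimensions.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem{OAI1}
OpenAI.
\newblock Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch.
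\newblock Preprint, github.com/openai/math, 2026.

\bibitem{SCI}
E.~Somersalo, M.~Cheney, and D.~Isaacson.
\newblock Existence and uniqueness for electrode models for electric current computed tomography.
\newblock {\em SIAM J. Appl. Math.}, 52:1023--1040, 1992.

\end{thebibliography}

\end{document}
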